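\documentclass{amsart}
\usepackage{amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand\R{\mathbb{R}}
\newcommand\Hy{\mathbb{H}}
\newcommand\B{\mathcal B}
\newcommand\K{\mathcal K}
\newcommand\Lc{\mathcal L}
\newcommand\Pk{\mathcal P}
\newcommand\Sd{\mathcal S}
\newcommand\Hm{\mathcal H}

\begin{document}
\title[Hausdorff Dimension of Ball Packings]
{A Positive Operator Approach to the Hausdorff Dimension of Ball Packings:
The Soddy Packing is Extremal in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Falk and Nussbaum obtained rigorous bounds on Hausdorff dimension by using the
strictly positive eigenfunction of one positive linear operator as a test
function for another. The error is controlled by a priori bounds on second
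partial derivatives of the eigenfunction. We apply this idea to find the
smallest possible Hausdorff dimension of the set which remains when disjoint
round balls are removed from $\R^3$. The minimum is the dimension $\delta$ of
the residual set of the Soddy (three dimensional Apollonian) packing,
numerically $2.4739\ldots$. In fact, every residual set has positive
$\delta$-dimensional measure, and the radii of every complete packing satisfy
$\sum r_j^{\delta}=\infty$. Among packings whose residual set is the limit set
of a geometrically finite group, the Soddy packing is the only minimizer. The
proof transplants the positive eigenfunction of the Soddy group to an
arbitrary packing. The result is a subsolution because certain mixed partial
derivatives of the eigenfunction are nonpositive, and we establish these signs
by finding a cone of functions which is preserved by the resolvent of the
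Laplacian. No computer calculation is used.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We are concerned with the question of how small a set can be left over when
disjoint balls are removed from three dimensional space. By a {\it packing} we
shall mean a family $\Pk$ of pairwise disjoint open round balls in
$S^3=\R^3\cup\{\infty\}$, no two of which are complementary. Its {\it residual
set} is $\Lambda(\Pk)=S^3\setminus\bigcup_{B\in\Pk}B$. Nothing is assumed about
the sizes of the balls, their tangencies, or their symmetries.

The classical example is the {\it Soddy packing} $\Sd$ of \cite{Soddy}. One
starts from five mutually tangent balls and repeatedly replaces one ball of
such a quintuple by the other ball tangent to the remaining four. Boyd
\cite{Boyd} proved that the balls so obtained are disjoint and leave a set of
volume zero; see also \cite{Maxwell}. Throughout the paper we write
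\begin{equation*}
\delta=\dim_H\Lambda(\Sd).
\end{equation*}
The numerical value found in \cite{BDP} is $\delta\approx2.4739465$. We make no
use of this value, and we prove by hand that $2.4<\delta<3$.

The problem of whether the Apollonian construction is the most efficient way of
filling a region with balls goes back to Melzak \cite{Melzak}, who posed it for
disks in the plane; see \cite{Wilker} and the introduction of \cite{MN}. Larman
\cite{Larman1} proved that the residual set of any packing of a square by disks
has dimension at least $1.03$. Taking plane sections gives the bound $2.03$ in
space (compare \cite{Larman2}), and we know of no better general bound in the
literature. Plane sections cannot give the sharp result, because the Apollonian
gasket has dimension $1.3056\ldots$ (see \cite{VW}). Other self-similar packings
of space have been studied numerically, for example in \cite{BH}, and extremal
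questions for limit sets of Kleinian groups are raised in \cite{DSV}.

In this paper we solve the three dimensional problem. We show that for every
packing $\Pk$ and every open set $U$ which meets $\Lambda(\Pk)$,
\begin{equation}
\label{1.1}
\Hm^{\delta}(\Lambda(\Pk)\cap U)>0,
\qquad\text{and hence}\qquad \dim_H\Lambda(\Pk)\ge\dim_H\Lambda(\Sd),
\end{equation}
where $\Hm^s$ denotes $s$-dimensional Hausdorff measure. It follows that the
Soddy packing also has the least exponent of convergence, and that residual
sets in $\R^n$, $n\ge3$, have dimension at least $n-3+\delta$. We also
determine the case of equality for limit sets of geometrically finite groups.

Our starting point is the method of Falk and Nussbaum \cite{FN}, which has two
ingredients. First, an inequality $Lv\ge\lambda v$ for a positive operator $L$
and a single positive function $v$ bounds the spectral radius of $L$ from
below, and a very good choice of $v$ is the exact eigenfunction of a related
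operator. Second, the error made in passing from one operator to the other
involves second derivatives of that eigenfunction. These can be estimated
without knowing the eigenfunction, because it is a limit of normalized iterates
and inherits the differential inequalities which they satisfy. In \cite{FN},
the two operators are a transfer operator and a matrix approximating it. Here
they belong to two different packings, and since we want the sharp constant, we
must determine the sign of the error.

The argument runs as follows. Each ball $B$ bounds a half-space in hyperbolic
space $\Hy^4$. Let $\tau_B$ be the hyperbolic sine of the signed distance to
this half-space. The symmetry group of $\Sd$ has a positive eigenfunction $w$,
with $\Delta w+\lambda w=0$ and $\lambda=\delta(3-\delta)$, and $w$ can be
written as a function $W(t_1,t_2,t_3,t_4)$ of the values of $\tau_B$ for four
mutually tangent balls. If we substitute the functions $\tau_i$ of any four
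disjoint balls, with unit normal vectors $v_i$, the chain rule gives
\begin{equation}
\label{1.2}
(\Delta+\lambda)\,W(\tau_1,\ldots,\tau_4)
=\sum_{i\ne j}\big(1+\langle v_i,v_j\rangle\big)
\frac{\partial^2W}{\partial t_i\partial t_j}.
\end{equation}
Disjointness says that $1+\langle v_i,v_j\rangle\le0$. Thus we obtain a
subsolution wherever the mixed partial derivatives of $W$ are nonpositive.
Using at each point the nearest balls of $\Pk$, we piece these local
subsolutions together into a global one, and \eqref{1.1} follows from the
maximum principle.

The main work lies in proving the required signs. The inequalities
$\partial_i\partial_jW\le0$ do not by themselves give boundary conditions
suitable for a maximum principle. We place them in a larger system, in which the
directions of differentiation vary from point to point, and we show that this
system is preserved by the resolvent $(\mu-\Delta)^{-1}$.

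Several other ideas in the proof have a history. Comparing an arbitrary packing
with a configuration of mutually tangent balls is the principle behind the
simplex bounds of Rogers \cite{Rogers} and B\"or\"oczky \cite{Boroczky}, and
behind Miyamoto's volume bound for hyperbolic manifolds with geodesic boundary
\cite{Miyamoto}. The way in which the signs are used in \eqref{1.2} is the one
familiar from Slepian's inequality \cite{Slepian}. The connection between
dimension and positive eigenfunctions of $\Delta$ is due to Patterson and
Sullivan (see \cite{Sullivan2}), and our proof that a cone is invariant is in
the spirit of Hamilton's maximum principle for systems \cite{Hamilton}.

The paper is arranged as follows. Section~\ref{sec:prelim} contains a
comparison lemma and the facts we need about the Soddy group. In
Section~\ref{sec:pack}, we state our results and the properties of $w$ on which
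they depend, and we prove \eqref{1.1}. The properties of $w$ are established in
Sections~\ref{sec:smooth}--\ref{sec:faces}. Section~\ref{sec:smooth} deals with
the smoothness of $W$, Section~\ref{sec:cone} with the signs of its partial
derivatives, and Section~\ref{sec:faces} with its restrictions to the faces of a
fundamental domain. In Section~\ref{sec:equal}, we treat the case of equality.

\section{Preliminaries}
\label{sec:prelim}

We realize $\Hy^d$ as the upper sheet of $\langle p,p\rangle=-1$ in Minkowski
space $\R^{d,1}$, and write $\Delta_d$ for its (nonpositive) Laplacian, with
$\Delta=\Delta_4$. The linear functions $\tau_v(p)=\langle p,v\rangle$ satisfy
\begin{equation}
\label{2.1}
\Delta_d\tau_v=d\,\tau_v,\qquad
\nabla\tau_v\cdot\nabla\tau_{v'}=\tau_v\tau_{v'}+\langle v,v'\rangle.
\end{equation}
We identify $S^3$ with the ideal boundary of $\Hy^4$. A ball $B$ is then the
ideal boundary of a half-space $\{\tau_B<0\}$, where $\tau_B=\tau_{v_B}$ and
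$\langle v_B,v_B\rangle=1$. For distinct balls of a packing,
\begin{equation}
\label{2.2}
\langle v_B,v_{B'}\rangle\le-1\qquad\text{and}\qquad\tau_B+\tau_{B'}>0,
\end{equation}
with equality in the first relation exactly when the balls are tangent. In the
upper half-space model $\{(x,y):x\in\R^3,\ y>0\}$, the Euclidean ball $E$ with
center $x_0$ and radius $r$ has $\tau_E=(|x-x_0|^2+y^2-r^2)/(2ry)$.

The following lemma takes the place of the comparison principle for positive
operators used in \cite{FN}.

\begin{lem}
\label{lem:compare}
Let $\Pk$ be a packing and let $2<s<3$. Suppose that $u:\Hy^4\to(0,1]$ has
locally Lipschitz gradient, that $\Delta u+s(3-s)u\ge0$ almost everywhere, and
that $u\le(1+\tau_B^2)^{-s/2}$ on $\{\tau_B<0\}$ for each $B\in\Pk$. If
$\zeta\in S^3$ and $\limsup_{p\to\zeta}u(p)>0$, then
$\Hm^s(\Lambda(\Pk)\cap U)>0$ for every neighborhood $U$ of $\zeta$.
\end{lem}
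\begin{proof}
We use the upper half-space model with $\zeta\ne\infty$, and write
$\lambda=s(3-s)<9/4$. For a ball $E$, put $u_E=(1+\tau_E^2)^{-s/2}$. By
\eqref{2.1},
\begin{equation*}
(\Delta+\lambda)u_E=-s(s-2)(1+\tau_E^2)^{-1}u_E\le0.
\end{equation*}
Also, $(\Delta+\lambda)y^{3/2}=(\lambda-9/4)y^{3/2}\le0$.

Let $E_0$ be a ball centered at $\zeta$ with $\bar E_0\subset U$. Let
$E_1,\ldots,E_n$ be open balls, with radii $r_j$, which cover the compact set
$\Lambda(\Pk)\cap\bar E_0$. Define
\begin{equation*}
D=\{\tau_{E_0}<0\}\cap\bigcap_{j=1}^n\{\tau_{E_j}>0\},\qquad
\phi=u-\sum_{j=0}^nu_{E_j}-\epsilon y^{3/2},\qquad\epsilon>0.
\end{equation*}
On the boundary of $D$ in $\Hy^4$, some $u_{E_j}$ equals $1$, so $\phi<0$. The
ideal boundary of $D$ is a compact subset of $\bigcup_{B\in\Pk}B$. Hence
$u=O(y^s)$ in $D$, and $\phi<0$ there when $y$ is small. The positive part
$\phi_+$ of $\phi|_D$ therefore has compact support in $D$. Since
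$(\Delta+\lambda)\phi\ge0$, we obtain
$\int|\nabla\phi_+|^2\le\lambda\int\phi_+^2$. The bottom of the spectrum of
$-\Delta$ on $\Hy^4$ is $9/4$, so $\phi_+=0$. Letting $\epsilon\to0$, we find
that $u\le\sum_{j=0}^nu_{E_j}$ on $D$.

Since $u_{E_0}(p)\to0$ as $p\to\zeta$, there is a point $p=(x,y)$, independent of
the covering, with $\tau_{E_0}(p)<0$ and $c:=u(p)-u_{E_0}(p)>0$. If
$r_j\le y/2$ for all $j\ge1$, then $\tau_{E_j}(p)\ge3y/(8r_j)$. Thus $p\in D$ and
$c\le\sum_{j\ge1}(3r_j/y)^s$, which proves the lemma.
\end{proof}

We next describe the Soddy group. Fix five mutually tangent balls
$B_1,\ldots,B_5$ and put $t_i=\tau_{B_i}$. The Gram matrix $G$ of their normal
vectors has $G_{ii}=1$ and $G_{ij}=-1$ for $i\ne j$. Inverting it, we find that
in the coordinates $t=(t_1,\ldots,t_5)$, the space $\Hy^4$ is given by
\begin{equation*}
Q(t):=\tfrac13S^2-\sum_{i=1}^5t_i^2=2,\qquad S:=\sum_{i=1}^5t_i>0.
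\end{equation*}
We shall constantly use the linear functions
\begin{equation*}
\xi_i=\tfrac12\partial_iQ=\tfrac13S-t_i,\qquad\Sigma=t_1+t_2+t_3+t_4,
\end{equation*}
where $\partial_i=\partial/\partial t_i$. Note that $\sum_i\xi_it_i=Q(t)$, and
that
\begin{equation}
\label{2.3}
\xi_k+\xi_l+\xi_m=t_i+t_j>0\quad\text{on $\Hy^4$ if }\{i,j,k,l,m\}=\{1,\ldots,5\}.
\end{equation}
From \eqref{2.1} we obtain
\begin{equation}
\label{2.4}
\nabla\xi_i\cdot\nabla t_j=\xi_it_j-1-G_{ij},\qquad
\nabla\xi_i\cdot\nabla\xi_j=\xi_i\xi_j+G_{ij}+\tfrac13.
\end{equation}
Each of $S$ and $\Sigma$ is a positive multiple of the hyperbolic cosine of the
distance to a fixed point. For $S$, this point is
$o=\sqrt{3/5}\,(1,1,1,1,1)$.

Let $\Gamma$ be generated by the permutations of the coordinates and by the
reflection $t_5\mapsto\Sigma-t_5$ in the hyperplane $\xi_5=0$. This hyperplane
makes an angle $\pi/6$ with $\{t_4=t_5\}$ and is orthogonal to $\{t_i=t_j\}$ for
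$i,j\le4$. Thus $\Gamma$ is the discrete reflection group $[3,3,3,6]$, with
fundamental domain
\begin{equation*}
F=\{t\in\Hy^4:\ t_1\le t_2\le t_3\le t_4\le t_5,\ \xi_5\ge0\},
\end{equation*}
and $\Sd$ is the orbit of $B_1$ (see \cite{Boyd} and \cite{Maxwell}). An ideal
point of $F$ with $t_1\ge0$ has $\xi_it_i=0$ for all $i$, and so is the point
$(0,0,1,1,1)$ at which $B_1$ touches $B_2$. It follows that the limit set of
$\Gamma$ is $\Lambda(\Sd)$, that $F\cap\{t_1\ge0\}$ has finite volume, and that
$\Gamma$ is geometrically finite (see \cite{Bowditch}). The remaining part of $F$
is swept out by the normals to the face $F\cap\{t_1=0\}$.

\begin{thm}
\label{thm:sullivan}
(See \cite{Sullivan1}, \cite{Sullivan2}, and \cite{Tukia}.) Suppose that the
limit set of a geometrically finite discrete group of isometries of $\Hy^4$ has
Hausdorff dimension $s>3/2$. Then the bottom of the spectrum of $-\Delta$ on
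invariant functions which are square integrable on the quotient is $s(3-s)$. It
is a simple eigenvalue, with a positive eigenfunction
$\int|\langle p,\zeta\rangle|^{-s}\,dm(\zeta)$, where $m$ is a finite positive
measure on the limit set and ideal points are represented by normalized null
vectors. If the limit set is not $S^3$, then $s<3$.
\end{thm}

Torsion and orientation cause no difficulty here, since one can pass to a
subgroup of finite index. Because $\Lambda(\Sd)$ contains a sphere,
$\delta\ge2$ and Theorem~\ref{thm:sullivan} applies to $\Gamma$. From now on,
$\lambda=\delta(3-\delta)$, and $w$ is the positive eigenfunction for $\Gamma$
with $w(o)=1$.

\begin{lem}
\label{lem:value}
We have $2.4<\delta<3$.
\end{lem}
\begin{proof}
The $120$ images of $F\cap\{t_1\ge0\}$ under permutations form the ideal rectified
$4$-simplex, which has volume $V=2\pi^2/9$ (see \cite{KS}). Its facets in the
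hyperplanes $t_i=0$ are five regular ideal tetrahedra, of total volume
$A<5(1.015)$. Thus $V/A>0.432$. Define $f$ on $F$ by $f=1$ if $t_1\ge0$ and by
$f=e^{-0.9r}\cosh^{-3/2}r$ if $t_1=-\sinh r<0$. Integrating by parts,
\begin{equation*}
120\int_F\big(|\nabla f|^2-1.44f^2\big)
=A\Big(0.9-\frac34\int_0^{\infty}\frac{e^{-1.8r}}{\cosh^2r}\,dr\Big)-1.44V.
\end{equation*}
The last integral exceeds $\int_0^\infty e^{-2r}\cosh^{-2}r\,dr=2\log2-1$, so the
right side is less than $A(0.611-0.622)<0$. Hence $\delta(3-\delta)<1.44$, and
$\delta>2.4$. The upper bound is part of Theorem~\ref{thm:sullivan}.
\end{proof}

\section{Residual Sets of Ball Packings}
\label{sec:pack}

\subsection{The results}
Our goal is to prove the following two theorems.

\begin{thm}
\label{thm:main}
If $\Pk$ is any packing and $U\subset S^3$ is an open set which meets
$\Lambda(\Pk)$, then $\Hm^{\delta}(\Lambda(\Pk)\cap U)>0$. In particular, the
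minimum of $\dim_H\Lambda(\Pk)$ over all packings is $\delta$, and it is attained
by the Soddy packing.
\end{thm}

\begin{thm}
\label{thm:equal}
Suppose that $\Lambda(\Pk)$ is the limit set of a geometrically finite discrete
group of isometries of $\Hy^4$. Then $\dim_H\Lambda(\Pk)=\delta$ if and only if
$\Pk$ is the image of $\Sd$ under a M\"obius transformation.
\end{thm}

We begin by stating the properties of $w$ which are needed, postponing their
proof to Sections~\ref{sec:smooth}--\ref{sec:faces}. For a function $\phi$ of
some of the variables $t_i$, subscripts denote partial derivatives, and we put
\begin{equation*}
\Lc_d\,\phi=\sum_{i,j}(t_it_j+G_{ij})\phi_{ij}+d\sum_it_i\phi_i.
\end{equation*}
By \eqref{2.1}, $\Lc_4\phi$ is the Laplacian of $\phi$ regarded as a function on
$\Hy^4$. For $0\le k\le4$, let
\begin{equation*}
F_k=\{t\in F:\ t_{k+1}=\cdots=t_5\},
\end{equation*}
so that $F_4=F$ and $F_0=\{o\}$.

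\begin{thm}
\label{thm:faces}
For $0\le k\le4$, there is a $C^\infty$ function $W^k$, defined near the projection
of $F_k$ to $\R^k$, such that $w=W^k(t_1,\ldots,t_k)$ on $F_k$. The function
$W=W^4$ is symmetric, and at every point of $F_k$,
\begin{gather}
\label{3.1}
W_i=W^k_i\quad(i\le k),\qquad W_i=0\quad(k<i\le4),\\
\label{3.2}
W^k_{ij}\le0\quad(i\ne j),\\
\label{3.3}
(\Lc_4+\lambda)W^k\ge0.
\end{gather}
Furthermore, $w\le1$ on $\Hy^4$, and $w\le(1+t_1^2)^{-\delta/2}$ where $t_1<0$.
\end{thm}

\subsection{Construction of the test function}
\label{subsec:test}
Let $\Pk$ be a packing with at least five balls. Only finitely many balls have
spherical radius above a given positive number, so the hyperplanes $\{\tau_B=0\}$
form a locally finite family. For $p\in\Hy^4$, let $a_1\le\cdots\le a_5$ be the
five smallest of the numbers $\tau_B(p)$, $B\in\Pk$. They depend continuously on
$p$. For $h\in\R$, let $m(h)\in\R^5$ have coordinates $m_i=\min(a_i,h)$. Our first
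step is to show that such a truncation produces a point of $F$.

\begin{lem}
\label{lem:fold}
There is a continuous function $h$ on $\Hy^4$, with $0<h\le a_5$, such that
$\pi(p):=m(h(p))\in F$ for all $p$. It is invariant under every isometry which
preserves $\Pk$.
\end{lem}
\begin{proof}
Let $h_-=\max(0,-a_1)$. By \eqref{2.2}, $h_-<a_2$. For $h\le a_5$,
\begin{equation*}
3\xi_5(m(h))=m_1+m_2+m_3+m_4-2h.
\end{equation*}
The right side equals $m_1+m_2>0$ for $h_-<h\le a_3$, and is strictly decreasing
for $h\ge a_3$. Let $h_+$ be the largest number in $[a_3,a_5]$ at which it is
nonnegative. The derivative of $Q(m(h))$ is $2\xi_5(m(h))$ times the number of
indices with $a_i>h$, so $Q(m(h))$ is strictly increasing on $[h_-,h_+]$. At
$h=h_-$ it has the value $-2h_-^2\le0$. It therefore suffices to prove that
$q:=Q(m(h_+))\ge2$. We then define $h(p)$ to be the solution of $Q(m(h))=2$ in
$(h_-,h_+]$.

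Put $c_i=\xi_i(m(h_+))$. Then $c_i\ge0$ for all $i$, and $c_i=0$ if $a_i>h_+$.
Hence $\sum c_ia_i=\sum c_im_i=q$, and a direct calculation gives
$\sum G_{ij}c_ic_j=-2q$. If $\tau_i$ is the function whose value at $p$ is $a_i$,
then \eqref{2.1} and \eqref{2.2} imply that
\begin{equation*}
0\le\Big|\sum_ic_i\nabla\tau_i\Big|^2\le\Big(\sum_ic_ia_i\Big)^2
+\sum_{i,j}G_{ij}c_ic_j=q^2-2q.
\end{equation*}
Thus $q\notin(0,2)$. But $q$ is a continuous function of $p$, and it is positive
at points where $a_1=0$. Since $\Hy^4$ is connected, $q\ge2$ everywhere.
\end{proof}

\begin{lem}
\label{lem:sub}
The function $u=w\circ\pi$ satisfies the hypotheses of Lemma~\ref{lem:compare}
with $s=\delta$.
\end{lem}
\begin{proof}
The upper bounds follow from Theorem~\ref{thm:faces}, since the first coordinate
of $\pi(p)$ is $a_1$ when $a_1<0$. Let $J(p)$ be the list of those balls for which
$\tau_B(p)<h(p)$, arranged so that $\tau_B(p)$ is nondecreasing. If $J(p)$ has
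length $k$, then $k\le4$ and $\pi(p)\in F_k$. Only finitely many lists occur on a
bounded set. On the set where $J(p)$ equals a fixed list $J$, with functions
$\tau_1,\ldots,\tau_k$ and normal vectors $v_1,\ldots,v_k$, we have
\begin{equation*}
u=u_J:=W^k(\tau_1,\ldots,\tau_k).
\end{equation*}

Define a vector field by $X(p)=\nabla u_{J(p)}(p)$. By \eqref{3.1},
\begin{equation*}
X(p)=\sum_{i=1}^4W_i(\pi(p))\,\nabla\tau_i(p),
\end{equation*}
where $\tau_1,\ldots,\tau_4$ belong to four balls giving the values
$a_1,\ldots,a_4$. This expression does not depend on how ties are broken.
Indeed, balls outside $J(p)$ have coefficient zero, and tied balls in $J(p)$ have
equal coefficients because $W$ is symmetric. Every ordering which occurs close to
$p$ is a possible ordering at $p$, so $X$ is continuous.

Thus $u$ and $X$ are continuous, and locally each agrees at every point with one
of finitely many smooth functions. They are therefore locally Lipschitz.
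Lipschitz functions which agree on a measurable set have the same derivative
almost everywhere on it. Hence $\nabla u=X$, and $\Delta u=\Delta u_J$ almost
everywhere on $\{J(p)=J\}$. By \eqref{2.1}, we have almost everywhere on this set
\begin{equation}
\label{3.4}
(\Delta+\lambda)u=(\Lc_4+\lambda)W^k
+\sum_{i\ne j}\big(1+\langle v_i,v_j\rangle\big)W^k_{ij},
\end{equation}
where $W^k$ and its derivatives are evaluated at $\pi(p)$. All terms on the right
are nonnegative by \eqref{2.2}, \eqref{3.2}, and \eqref{3.3}.
\end{proof}

\subsection{The lower bound and its consequences}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $U$ is a ball which is not contained in $\Lambda(\Pk)$. It then
contains a point $\zeta\in\partial B$ for some $B\in\Pk$. If $\Pk$ has fewer than
five balls, we add more, which only makes $\Lambda(\Pk)$ smaller. By
Lemmas~\ref{lem:compare} and \ref{lem:sub}, it remains to show that
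$\limsup_{p\to\zeta}u(p)>0$.

Suppose that $t\in F$ and $t_1=0$. The inequality $\xi_4+\xi_5\ge0$ gives
$S\le3(t_2+t_3)\le6t_3$, and $S^2\ge6$. Hence $t_3>1/3$. Also,
$2=\sum\xi_it_i\ge\xi_2t_2$, and $\xi_2\ge t_2/3$ by \eqref{2.3}. If $t_2\ge1/3$,
these inequalities bound $t_2$ and $\xi_2$, and hence $S$. The set
$C=\{t\in F:t_1=0,\ t_2\ge1/3\}$ is therefore compact.

Let $P$ be the hyperplane $\{\tau_B=0\}$. For $p\in P$, we have $a_1=0$, so
$a_3\ge\min(a_3,h)>1/3$. Thus the open subsets $P\cap\{\tau_{B'}<1/3\}$ of $P$, for
$B'\ne B$, are pairwise disjoint. Each lies in the hyperbolic ball or horoball
$\{\tau_B+\tau_{B'}<1/3\}$, so none contains a half-space of $P$. Since half-spaces
are connected, these sets do not cover any half-space of $P$. There are therefore
points $p\in P$ arbitrarily close to $\zeta$ with $a_2\ge1/3$. At such points
$\pi(p)\in C$, and $u(p)\ge\min_Cw>0$.
\end{proof}

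\begin{cor}
\label{cor:radii}
Let $U\subset\R^3$ be a bounded, connected open set. Suppose that disjoint open
balls of radii $r_j$, each a proper subset of $U$, cover $U$ up to a set of volume
zero. Then $\sum_jr_j^{\delta}=\infty$.
\end{cor}
\begin{proof}
Since $U$ is connected, it meets the residual set $\Lambda$. By
Theorem~\ref{thm:main}, $U$ contains a closed ball $E$ with
$\Hm^\delta(\Lambda\cap E)>0$. For small $\epsilon$, the
$\epsilon$-neighborhood of $\Lambda\cap E$ has volume at most
\begin{equation*}
4\pi\sum_j\min(\epsilon r_j^2,r_j^3)=4\pi\epsilon^{3-\delta}\sum_jr_j^{\delta}
\min\big\{(\epsilon/r_j)^{\delta-2},(r_j/\epsilon)^{3-\delta}\big\}.
\end{equation*}
If $\sum r_j^\delta<\infty$, this is $o(\epsilon^{3-\delta})$ by dominated
convergence, because $2<\delta<3$. Then $\Lambda\cap E$ can be covered by
$o(\epsilon^{-\delta})$ balls of radius $2\epsilon$, which is a contradiction.
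\end{proof}

The exponent in Corollary~\ref{cor:radii} cannot be increased. The number of balls
of radius at least $r$ in a Soddy packing of a ball grows like $r^{-\delta}$ (see
\cite{Kim}), so for this packing $\sum r_j^s<\infty$ whenever $s>\delta$.

\begin{cor}
\label{cor:higher}
Let $n\ge3$, and let $\Lambda$ be the complement of a union of disjoint open balls
in $\R^n$. Then $\Hm^{n-3+\delta}(\Lambda\cap U)>0$ for every open set $U$ which
meets $\Lambda$.
\end{cor}
\begin{proof}
As before, we may assume that $U$ is a ball which meets the boundary of one of the
given balls $B$. Choose a three dimensional affine subspace through a point of
$U\cap B$ and a point of $U\setminus\bar B$. Every nearby parallel subspace meets
$U\cap\partial B$, and so meets $\Lambda\cap U$ in a set of positive $\Hm^\delta$
measure by Theorem~\ref{thm:main}. The result follows from the inequality
$\int^*\Hm^\delta(A\cap\varpi^{-1}(x))\,dx\le C\,\Hm^{n-3+\delta}(A)$ for an
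orthogonal projection $\varpi:\R^n\to\R^{n-3}$ (Theorem 7.7 of \cite{Mattila}).
\end{proof}

\begin{remark}
We do not claim that Corollary~\ref{cor:higher} is sharp when $n\ge4$. The angle
which is $\pi/6$ above becomes $\frac12\arccos(1/(n-1))$, and the analogue of
$\Gamma$ is then not discrete.
\end{remark}

\section{Invariant Functions of Four Variables}
\label{sec:smooth}

Let $\B$ denote the space of $\Gamma$-invariant $C^\infty$ functions on $\Hy^4$ each
of whose covariant derivatives is bounded. Write $t'=(t_1,\ldots,t_4)$ and
$q(t')=\frac12\Sigma^2-\sum_{i\le4}t_i^2$. Then
\begin{equation}
\label{4.1}
Q(t)=q(t')-\tfrac32\xi_5^2,\qquad
\xi_i=\tfrac12\Sigma-t_i-\tfrac12\xi_5\quad(i\le4).
\end{equation}
Thus $t\mapsto t'$ folds $\Hy^4$ along the hyperplane $\xi_5=0$ onto the region
$\{q\ge2,\ \Sigma>0\}$. A smooth invariant function $f$ is even across this
hyperplane. By Whitney's theorem on even functions \cite{Whitney}, $f=W(t')$,
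where $W$ is symmetric and is smooth up to and across the boundary $q=2$. In this
section and the next, $W$ denotes the function associated in this way with $f$.
The function associated with $\Delta f$ is $\Lc_4W$.

The linear vector fields
\begin{equation*}
L_{ij}=\xi_j\partial_i-\xi_i\partial_j
\end{equation*}
annihilate $Q$, and so are Killing fields of $\Hy^4$. The function $L_{ij}f$ is odd
under the transposition $(ij)$, so it vanishes where $t_i=t_j$. Since $W$ does not
depend on $t_5$,
\begin{equation}
\label{4.2}
L_{i5}f=\xi_5W_i,\qquad L_{il}f=\xi_lW_i-\xi_iW_l\qquad(i,l\le4).
\end{equation}
We shall work on the union of the images of $F$ under permutations of $t'$, namely
\begin{equation*}
\Omega=\{t\in\Hy^4:\ \xi_5\ge0,\ t_i\le t_5\text{ for }i\le4\}.
\end{equation*}
On $\Omega$ we have $\xi_i\ge\xi_5\ge0$. By \eqref{2.3}, at most one of
$\xi_1,\ldots,\xi_4$ vanishes at a point of $\Omega$. The points where one of them
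does vanish need special care, because we shall divide by these functions. Let
\begin{equation*}
\Pi=\{t\in\Hy^4:\ \xi_4=\xi_5=0\}.
\end{equation*}

\begin{lem}
\label{lem:ridge}
If $f$ is smooth and $\Gamma$-invariant, then $W_4$ and all its partial derivatives
of order one and two vanish on $\Pi$.
\end{lem}
\begin{proof}
The field $L_{45}$ generates the rotations about the two dimensional plane $\Pi$,
and $\Gamma$ contains the rotation through $\pi/3$. Hence the Taylor polynomial of
$f$ of degree five in the normal directions is invariant under all rotations. If
$\rho$ is the distance to $\Pi$, it follows that $L_{45}f=O(\rho^6)$, and that the
smooth function $W_4=L_{45}f/\xi_5$ is $O(\rho^5)$. By \eqref{4.1}, the functions
$\ell=\frac12\Sigma-t_4$ and $\xi_5^2=\frac23(q-2)$ are smooth coordinates
transverse to the image of $\Pi$ in the space of the variables $t'$. The Taylor
expansion of $W_4$ contains only monomials $\ell^a(\xi_5^2)^b$ with $a+2b\ge5$, and
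for these $a+b\ge3$.
\end{proof}

\begin{lem}
\label{lem:growth}
If $f\in\B$, there is a constant $C$ such that on $\Omega$, for $i,j\le4$,
\begin{equation*}
|W_i|\le C\Sigma\min(1,\xi_i),\qquad|W_{ij}|\le C\Sigma^2\min(1,\xi_i,\xi_j).
\end{equation*}
\end{lem}
\begin{proof}
The fields $L_{i5}$ and their covariant derivatives are $O(\Sigma)$. If a function
vanishes on $\{\xi_5=0\}$ and all its covariant derivatives are $O(\Sigma^a)$, then
Taylor's formula on balls of unit radius shows that the same bounds hold for its
quotient by $\xi_5$. Since $W_i=L_{i5}f/\xi_5$ and $W_{ij}=L_{j5}W_i/\xi_5$, the
functions $W_i$ and $W_{ij}$ on $\Hy^4$, with all their covariant derivatives, are
$O(\Sigma)$ and $O(\Sigma^2)$, respectively. By Lemma~\ref{lem:ridge}, $W_4$ and
$W_{4j}$ vanish on $\Pi$. On $\Omega$ we have $0\le\xi_5\le\xi_4$, so the distance to
$\Pi$ is $O(\xi_4)$. This gives the estimates for the index $4$, and the others
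follow by symmetry.
\end{proof}

We also need the gradient of $W_4$ at a point of $\Omega$ where $t_4=t_5$ and
$\xi_5>0$. Near such a point, $t_5$ is a smooth function of $t'$ with
$\partial_it_5=-\xi_i/\xi_5$, and $W_4$ vanishes on the hypersurface $t_4=t_5$. Hence
there is a number $\kappa$ such that
\begin{equation}
\label{4.3}
W_{4i}=-\kappa\xi_i\quad(i\le3),\qquad W_{44}=-2\kappa\xi_5.
\end{equation}
If $W_4\ge0$ on $\Omega$, then $\kappa\ge0$, since decreasing $t_4$ leads into
$\Omega$.

\section{The Signs of the Partial Derivatives}
\label{sec:cone}

Let $e_1,\ldots,e_5$ be the standard basis of $\R^5$. We call a vector {\it
admissible} at a point of $\Omega$ if it is $e_i$ with $i\le4$, or if it has the form
\begin{equation*}
e_i-\alpha e_l,\qquad i,l\le4,\quad i\ne l,\quad t_i\le t_l,\quad\alpha>0,\quad
\alpha\xi_l\le\xi_i.
\end{equation*}
Let $\K$ be the cone of all $f\in\B$ which satisfy the following conditions at every
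point of $\Omega$.

\smallskip
\noindent(H5.1): $-dW(a)\le0$ for every admissible vector $a$.

\smallskip
\noindent(H5.2): $d^2W(a,b)\le0$ for all admissible vectors $a$ and $b$ with disjoint
supports.

\smallskip
\noindent Here $dW(a)=\sum_ia_iW_i$ and $d^2W(a,b)=\sum_{i,j}a_ib_jW_{ij}$. When
$\xi_l>0$, we write
\begin{equation*}
a_{il}=e_i-(\xi_i/\xi_l)e_l.
\end{equation*}
We allow $l=5$ in this notation, in which case $a_{i5}$ acts on $W$ as $e_i$ does.
The symmetry of $W$ shows that if $i,l\le4$ and $b_i=b_l=0$, then
\begin{equation}
\label{5.1}
dW(e_i-e_l)=d^2W(e_i-e_l,b)=0\quad\text{where }t_i=t_l.
\end{equation}

The differential equations for these derivatives are simplest in hyperbolic spaces
of higher dimension. Regard $\Hy^4$ as a subspace of $\Hy^d$, and extend $t_i$ and
$\xi_i$ as linear functions $\tau_v$ with the same vectors $v$. Then \eqref{2.4}
remains valid, and $\Delta_d\phi(t')=\Lc_d\phi$. On $\Hy^d$ we have $Q(t)\ge2$. By
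\eqref{4.1}, each point of $\Hy^d$ therefore has the same coordinates $t'$ as a point
of $\Hy^4$, which we call its {\it shadow}, at which $\xi_5$ is nonnegative and at
least as large. Consequently $\xi_1,\ldots,\xi_4$ are no larger at the shadow. Since
$\xi_i/\xi_l=1+(t_l-t_i)/\xi_l$, we obtain the following observation.
\begin{equation}
\label{5.2}
\parbox{0.82\textwidth}{Suppose that the shadow of a point lies in $\Omega$, and that
$t_i\le t_l$ and $\xi_l>0$ there, with $i,l\le4$. Then the vector $a_{il}$, computed at
the point, is admissible at the shadow.}
\end{equation}

Differentiation gives $\partial_i\Lc_d=(\Lc_{d+2}+d)\partial_i$. If we put $c_0=0$,
$c_1=4$, $c_2=10$, and $M_\nu=\Lc_{4+2\nu}+c_\nu$, it follows that
\begin{equation}
\label{5.3}
\partial_i\Lc_4=M_1\partial_i,\qquad\partial_i\partial_j\Lc_4=M_2\partial_i\partial_j.
\end{equation}
For a function $\phi(t')$, $\nu=1,2$, and distinct $k,l\le4$, equations \eqref{2.1} and
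\eqref{2.4} give
\begin{equation}
\label{5.4}
\begin{aligned}
(\Delta_{4+2\nu}+c_\nu)\phi&=M_\nu\phi,\\
(\Delta_{2+2\nu}+c_{\nu-1})(\xi_l\phi)&=\xi_lM_\nu\phi-4\phi_l,\\
\Delta_4(\xi_k\xi_l\phi)&=\xi_k\xi_lM_2\phi-4\xi_k\phi_l-4\xi_l\phi_k-\tfrac43\phi.
\end{aligned}
\end{equation}
Finally, since $|\nabla\Sigma|^2=\Sigma^2-8$, we have
\begin{equation}
\label{5.5}
M_\nu\Sigma^6\le88\,\Sigma^6,\qquad\nu=1,2.
\end{equation}

Fix $\mu=100$ and let $R=(\mu-\Delta)^{-1}$. This operator is convolution with a
positive, integrable, radial kernel. It preserves boundedness and
$\Gamma$-invariance, and elliptic estimates on unit balls show that $R(\B)\subset\B$.
The main result of this section is the following.

\begin{thm}
\label{thm:cone}
The operator $R$ maps $\K$ into $\K$.
\end{thm}
\begin{proof}
Let $g\in\K$ and $f=Rg$. We prove (H5.$\nu$) for $f$, first for $\nu=1$ and then for
$\nu=2$. The two arguments are parallel and we give them together; when $\nu=2$, we
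use (H5.1) for $f$. Write $D[f]$ for $-dW(a)$ if $\nu=1$ and for $d^2W(a,b)$ if
$\nu=2$. Let $N$ be the supremum of $D[f]/\Sigma^6$ over all points of $\Omega$ and all
choices of vectors allowed in (H5.$\nu$). We assume that $N>0$ and derive a
contradiction.

\smallskip
{\it Step 1. The supremum is attained.} For $a=e_i-\alpha e_l$ and $b=e_j-\beta e_k$,
\begin{equation*}
d^2W(a,b)=W_{ij}-\alpha W_{lj}-\beta W_{ik}+\alpha\beta W_{lk}.
\end{equation*}
We have $\xi_i=O(\Sigma)$. Also, \eqref{2.3} gives
$3\max(\xi_k,\xi_l)\ge t_i+t_j\ge c/\Sigma$ for some $c>0$, because $\log(t_i+t_j)$ is a
Busemann function. Hence Lemma~\ref{lem:growth} shows that $D[f]=O(\Sigma^5)$, both for
$\nu=2$ and for $\nu=1$. A maximizing sequence of points is therefore bounded, and we
may assume that it converges and that the indices are fixed. If $\alpha\to\infty$ along
the sequence, then $\xi_l\to0$ and $\beta$ is bounded. By Lemma~\ref{lem:ridge}, $W_l$,
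$W_{lj}$, and $W_{lk}$ are then $O(\xi_l^2)$, so the terms containing $\alpha$ tend to
zero, and we may replace $a$ by $e_i$. The same applies to $\beta$. Passing to the
limit, we obtain a point $p\in\Omega$ and admissible vectors for which
$D[f]=N\Sigma^6>0$.

\smallskip
{\it Step 2. None of $\xi_1,\ldots,\xi_4$ vanishes at $p$.} Otherwise we may assume that
$p\in\Pi$. Then $t_4>t_i$ for $i\le3$, so the only admissible vector with a positive
fourth coordinate is $e_4$. By Lemma~\ref{lem:ridge}, this vector gives $D[f]=0$, and
deleting the fourth coordinate of any other vector does not change $D[f]$. We may
therefore assume that the vectors are supported in $\{1,2,3\}$.

Consider the geodesic which leaves $p$ with velocity $-2e_4-e_5$. Along it,
$\xi_5=0$, the function $\xi_4$ becomes positive, the functions $\xi_1,\xi_2,\xi_3$
initially decrease, and $t_1,t_2,t_3$ are multiplied by a common factor $\ge1$ whose
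initial derivative is zero. Thus for a short time the geodesic stays in $\Omega$ and our
vectors, held constant, remain admissible. The initial derivative of $D[f]$ is a linear
combination of partial derivatives of $W_4$ of order $\nu$, and it vanishes by
Lemma~\ref{lem:ridge}. The initial derivative of $\Sigma$ is $-2$. Hence
$D[f]/\Sigma^6$ increases, which is impossible.

\smallskip
{\it Step 3. We have $t_i<t_5$ at $p$ for all $i\le4$.} Otherwise we may assume that
$t_4=t_5$, and then all $\xi_i$ are positive by Step 2. Let $p(\theta)$ be the integral
curve of $-L_{45}$ with $p(0)=p$. For small $\theta\ge0$, it lies in $\Omega$. The
transposition $(45)$ exchanges $p(\theta)$ and $p(-\theta)$, and the derivative of
$\Sigma$ along the curve is $-\xi_5<0$. We shall find a smooth function $\psi$ such that,
for small $\theta$ of either sign,
\begin{equation}
\label{5.6}
\psi(\theta)\le N\,\Sigma(p(|\theta|))^6,\qquad\text{with equality at }\theta=0.
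\end{equation}
This is a contradiction, because it implies $\psi(\theta)\le\psi(0)-c|\theta|$ for some
$c>0$. For an index $l$, let $\bar l$ denote its image under $(45)$.

Suppose that $\nu=1$. Since $D[f]$ is affine in $\alpha$, we may take $a=a_{il}$ with
$l\le5$ and $t_i\le t_l$. By \eqref{4.2}, $D[f]=-L_{il}f/\xi_l$. This is positive, so
$t_i<t_l$, and in particular $i\le3$. Let $\psi(\theta)$ be the value of
$-L_{il}f/\xi_l$ at $p(\theta)$. For $\theta\ge0$, \eqref{5.6} holds by the definition of
$N$. For $\theta<0$, $\psi(\theta)$ is the value of $-dW(a_{i\bar l})$ at $p(|\theta|)$, so
\eqref{5.6} holds again.

Suppose now that $\nu=2$. We may assume that $b=e_j-\beta e_k$ is supported in
$\{1,2,3\}$. By (H5.1) and \eqref{4.3},
\begin{equation}
\label{5.7}
d^2W(e_4,b)=-\kappa(\xi_j-\beta\xi_k)\le0.
\end{equation}
If $a=e_4-\alpha e_l$, then either $\alpha=0$, or $t_l=t_4$ and $\alpha\le1$. In both cases
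\eqref{5.1} gives $D[f]=(1-\alpha)d^2W(e_4,b)\le0$, so this does not occur. If $a$ has two
nonzero coordinates in $\{1,2,3\}$, then $b=e_j$, and we interchange $a$ and $b$. We may
thus assume that $a=e_i-\alpha e_4$, with $i\le3$ and $\alpha\ge0$. By \eqref{5.7},
increasing $\alpha$ does not decrease $D[f]$, so we may take $a=a_{i4}$. Since $D[f]$ is
affine in $\beta$, we may also take $b=a_{jk}$, where $t_j\le t_k$, the value $k=5$ is
allowed, and $i,4,j,k$ are distinct.

If $\Phi$ is any smooth extension of $f$ to a neighborhood of $p$ in $\R^5$, then
$L_{jk}\xi_i=L_{jk}\xi_4=(t_j-t_k)/3$ gives
\begin{equation}
\label{5.8}
\xi_4\xi_k\,d^2\Phi(a_{i4},a_{jk})=L_{jk}L_{i4}f+\tfrac13(t_k-t_j)(\Phi_i-\Phi_4)
\quad\text{on }\Hy^4.
\end{equation}
The right side vanishes where $t_j=t_k$, since $L_{jk}L_{i4}f$ is odd under $(jk)$. From
this and \eqref{5.1}, we see that $t_j<t_k$ and $t_i<t_4$ at $p$. Let $\psi(\theta)$ be the
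value of $d^2W(a_{i4},a_{jk})$ at $p(\theta)$. Then \eqref{5.6} holds for $\theta\ge0$.

For $\theta<0$, we use the second extension $W'=W(t_1,t_2,t_3,t_5)$. The gradients of $W$
and $W'$ differ by a multiple of the normal $(\xi_1,\ldots,\xi_5)$. Comparing fourth
coordinates, we see that the multiple is $W_4/\xi_4$. Therefore \eqref{5.8} gives
\begin{equation*}
\xi_4\xi_k\big[d^2W(a_{i4},a_{jk})-d^2W'(a_{i4},a_{jk})\big]
=\tfrac13(t_k-t_j)(t_4-t_i)\frac{W_4}{\xi_4}.
\end{equation*}
The function $\xi_5W_4=L_{45}f$ is odd in $\theta$ and is nonnegative for $\theta>0$ by
(H5.1). The right side is therefore nonpositive for $\theta<0$. The value of
$d^2W'(a_{i4},a_{jk})$ at $p(\theta)$ is the value of $d^2W(a_{i5},a_{j\bar k})$ at
$p(|\theta|)$, and this is at most $N\Sigma(p(|\theta|))^6$. Thus \eqref{5.6} holds for
$\theta<0$ as well.

\smallskip
{\it Step 4. The remaining case.} By Step 3, all points of $\Hy^d$ close to $p$ have
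shadows in $\Omega$. Since $D[f]$ is affine in $\alpha$ and in $\beta$, we may assume that
each of our $\nu$ vectors is either a basis vector or a vector $a_{il}$ with $l\le4$. In the
second case, $t_i<t_l$ by \eqref{5.1}. Let $r$ be the number of vectors of the second
kind, and let $\eta$ be the product of the corresponding denominators $\xi_l$, with
$\eta=1$ if $r=0$.

We now regard $D[f]$ as a function on $\Hy^d$, where $d=4+2(\nu-r)$, by computing the
vectors $a_{il}$ at each point. Up to sign, $\eta D[f]$ is one of
\begin{gather*}
W_i,\qquad\xi_lW_i-\xi_iW_l,\qquad W_{ij},\qquad\xi_lW_{ij}-\xi_iW_{lj},\\
\xi_l\xi_kW_{ij}-\xi_i\xi_kW_{lj}-\xi_l\xi_jW_{ik}+\xi_i\xi_jW_{lk}.
\end{gather*}
Let $T=\Delta_d+c_{\nu-r}$. When we apply \eqref{5.4} to these expressions, the terms
with the coefficient $-4$ cancel in pairs, by equality of mixed partial derivatives.
Using \eqref{5.3}, we obtain
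\begin{equation*}
T(\eta D[f])=\eta D[\Delta f]-\tfrac43\epsilon\,d^2W(e_i-e_l,e_j-e_k),
\end{equation*}
where $\epsilon=1$ if $r=2$, and the last term is absent ($\epsilon=0$) otherwise. Since
$\Sigma^6$ is increasing in each variable, \eqref{5.4} and \eqref{5.5} give
\begin{equation*}
T(\eta\Sigma^6)\le88\,\eta\Sigma^6-\tfrac43\epsilon\,\Sigma^6.
\end{equation*}
By \eqref{5.2}, the function $\eta D[f]-N\eta\Sigma^6$ has a local maximum, equal to zero,
at $p$. Hence at $p$,
\begin{equation*}
\eta D[\Delta f]\le88\,\eta D[f]
+\tfrac43\epsilon\big[d^2W(e_i-e_l,e_j-e_k)-N\Sigma^6\big].
\end{equation*}
When $r=2$, the vectors $e_i-e_l$ and $e_j-e_k$ are admissible, so the bracket is
nonpositive. We conclude that
\begin{equation*}
D[g]=\mu D[f]-D[\Delta f]\ge12\,D[f]>0
\end{equation*}
at $p$. This contradicts $g\in\K$ and completes the proof.
\end{proof}

As in \cite{FN}, we now pass from the iterates to the eigenfunction.

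\begin{thm}
\label{thm:signs}
The eigenfunction $w$ satisfies (H5.1) and (H5.2) on $\Omega$.
\end{thm}
\begin{proof}
Let $\varphi$ be a smooth nondecreasing function which is $0$ on $(-\infty,-1]$ and $1$ on
$[-1/2,\infty)$. Let $g$ be the $\Gamma$-invariant function equal to $\varphi(t_1)$ on $F$.
The reflections in the walls of $F$, other than $(12)$, preserve $t_1$. On the wall
$t_1=t_2$ we have $t_1>0$, so $g=1$ near it. Hence $g\in\B$. Also, $g\in L^2(F)$, since
$F\cap\{t_1\ge-1\}$ has finite volume.

At most one $t_i$ is negative, so on $\Omega$,
\begin{equation*}
g=\varphi(t_1)+\varphi(t_2)+\varphi(t_3)+\varphi(t_4)-3.
\end{equation*}
The mixed partial derivatives of this expression vanish, which gives (H5.2). If $l\ne i$
and $t_i\le t_l$, then $t_l>0$ and $\varphi'(t_l)=0$, which gives (H5.1). Thus $g\in\K$.

By Theorem~\ref{thm:cone}, $g_n=(\mu+\lambda)^nR^ng\in\K$ for all $n$. By
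Theorem~\ref{thm:sullivan} and the spectral theorem, $g_n\to cw$ in $L^2(F)$, where $c>0$
because $\int_Fgw>0$. Since $(\mu-\Delta)^kg_n=(\mu+\lambda)^kg_{n-k}$, elliptic estimates
show that all derivatives converge locally uniformly. The derivatives $W_i$ and $W_{ij}$
then converge as well, by the formulas in the proof of Lemma~\ref{lem:growth}, and the
inequalities pass to the limit.
\end{proof}

\section{Restriction of the Eigenfunction to the Faces}
\label{sec:faces}

From now on, $W$ is the function associated with $w$. We have already seen that it is
smooth and symmetric.

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
For $k=4$, \eqref{3.2} is a special case of (H5.2), and \eqref{3.3} holds with equality.

Let $k\le3$, and write the points of $F_k$ as $(t_1,\ldots,t_k,h,\ldots,h)$. The equation
$Q=2$ and the condition $\xi_5\ge0$ determine $h$. Where $\xi_5>0$, it is a smooth function
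with
\begin{equation*}
\frac{\partial h}{\partial t_j}=-\frac{\xi_j}{(5-k)\xi_5},
\end{equation*}
and we define $W^k=W(t_1,\ldots,t_k,h,\ldots,h)$. By \eqref{2.3}, $\xi_5$ can vanish on
$F_k$ only if $k=3$, and then only on $\Pi$. The rotation through $\pi$ about $\Pi$ belongs
to $\Gamma$, fixes $t_1,t_2,t_3$, and acts on the hyperplane $t_4=t_5$ as a reflection. The
map $(t_1,t_2,t_3)$ folds this hyperplane along $\Pi$, so $W^3$ is smooth there also, by
Whitney's theorem. By continuity, it suffices to prove \eqref{3.1}--\eqref{3.3} at points
where $\xi_5>0$.

If $k<l\le4$, then $t_l=t_5$ on $F_k$, so $W_l=0$ by \eqref{4.2}. The chain rule now gives
$W^k_i=W_i$, which proves \eqref{3.1}. On $F_k$ we have $\xi_4=\xi_5$, and $W_{il}=W_{i4}$
for $i\le k<l\le4$. Differentiating again, we find for distinct $i,j\le k$ that
\begin{equation*}
W^k_{ij}=W_{ij}-\frac{4-k}{5-k}\,\frac{\xi_j}{\xi_4}\,W_{i4}
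=d^2W(e_i,e_j-\beta e_4),\qquad\beta=\frac{4-k}{5-k}\,\frac{\xi_j}{\xi_4}.
\end{equation*}
The vector $e_j-\beta e_4$ is admissible, so \eqref{3.2} follows from
Theorem~\ref{thm:signs}.

To prove \eqref{3.3}, consider $v=W^k(t_1,\ldots,t_k)-w$ as a function on $\Hy^4$ near the
given point. By \eqref{3.1}, $v$ and its gradient vanish on $F_k$, so its Hessian is a
quadratic form on the normal space. The permutations of $t_{k+1},\ldots,t_5$ preserve $v$
and act irreducibly on this space. The Hessian is therefore a multiple of the identity on
the normal space, and we may evaluate it on the normal vector $L_{45}$. This field
annihilates $t_1,\ldots,t_k$, so by \eqref{4.2} and \eqref{4.3},
\begin{equation*}
L_{45}^2v=-L_{45}(\xi_5W_4)=-\xi_5^2W_{44}=2\kappa\xi_5^3.
\end{equation*}
Hence
\begin{equation}
\label{6.1}
(\Lc_4+\lambda)W^k=\Delta v=2(4-k)\kappa\,\xi_5^3/|L_{45}|^2,
\end{equation}
and this is nonnegative by (H5.1).

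Next let $p$ be an interior point of $F$. By (H5.1), the numbers $W_i/\xi_i$,
$1\le i\le5$, where $W_5=0$, are nonincreasing in $i$. The geodesic from $p$ toward $o$ has
velocity $\dot t_i=c-c't_i$ with $c,c'>0$. This is also nonincreasing in $i$, and
$\sum\xi_i\dot t_i=0$. Chebyshev's inequality with the weights $\xi_i$ gives
\begin{equation*}
\sum_i(W_i/\xi_i)\,\dot t_i\,\xi_i\ge0.
\end{equation*}
Thus $w$ is nondecreasing along the segment from $p$ to $o$, and $w\le w(o)=1$.

Finally, suppose that $t_1(p)=-\sinh r<0$. Then $p=(\cosh r)p'-(\sinh r)v_{B_1}$, where
$t_1(p')=0$. For an ideal point $\zeta\notin B_1$ we have
$\langle v_{B_1},\zeta\rangle\ge0$, so
$|\langle p,\zeta\rangle|\ge(\cosh r)|\langle p',\zeta\rangle|$. The integral formula in
Theorem~\ref{thm:sullivan} now gives
$w(p)\le w(p')\cosh^{-\delta}r\le(1+t_1^2)^{-\delta/2}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main} and its corollaries.

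\section{The Case of Equality}
\label{sec:equal}

We first note that the inequalities of Theorem~\ref{thm:faces} are usually strict.

\begin{lem}
\label{lem:strict}
If $k\le3$, inequality \eqref{3.3} is strict on $F_k\setminus\Pi$. If $k=4$, inequality
\eqref{3.2} is strict on $F\setminus F_3$.
\end{lem}
\begin{proof}
The function $L_{45}w$ is annihilated by $\Delta+\lambda$, and so is real analytic. It is
not identically zero, since otherwise all $L_{ij}w$ would vanish by symmetry and $w$ would
be constant. By (H5.1), \eqref{4.2}, and the invariance of $w$ under permutations, it is
nonnegative on the convex set where $t_4\le t_5$ and all $\xi_i\ge0$. Hopf's boundary point
lemma shows that $\kappa>0$ in \eqref{4.3}, and the first assertion follows from
\eqref{6.1}.

By \eqref{5.3}, $(\Delta_8+10+\lambda)W_{ij}=0$ on $\Hy^8$, so $W_{ij}$ is real analytic
there. For $i\ne j$, it is not identically zero, by \eqref{4.3} and symmetry. It is
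nonpositive in a neighborhood in $\Hy^8$ of any point of $F\setminus F_3$, because the
shadows of nearby points lie in $\Omega$. The strong maximum principle gives the second
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
Suppose that $\Lambda(\Pk)$ is the limit set of the geometrically finite group $\Gamma'$
and has dimension $\delta$. Since $\delta<3$, the packing is infinite. Its balls are the
components of $S^3\setminus\Lambda(\Pk)$, so they are permuted by $\Gamma'$, and the
function $u$ of Lemma~\ref{lem:sub} is $\Gamma'$-invariant.

The convex hull of $\Lambda(\Pk)$ is the set on which all $\tau_B$ are nonnegative. Its
unit neighborhood has finite volume modulo $\Gamma'$ (see \cite{Bowditch}), and hence its
boundary has finite three dimensional volume modulo $\Gamma'$. At distance $r$ from the
hull, $u\le\cosh^{-\delta}r$, and $\int_0^\infty\cosh^{3-2\delta}r\,dr<\infty$. Thus $u$ is
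square integrable on the quotient. For a compactly supported cutoff function $\chi$ on the
quotient, Lemma~\ref{lem:sub} gives
\begin{equation*}
\int|\nabla(\chi u)|^2\le\lambda\int\chi^2u^2+\int|\nabla\chi|^2u^2.
\end{equation*}
Letting $\chi\to1$ with $\nabla\chi\to0$ uniformly, we obtain
$\int|\nabla u|^2\le\lambda\int u^2$. By Theorem~\ref{thm:sullivan}, $\lambda$ is the bottom
of the spectrum for $\Gamma'$. Therefore $(\Delta+\lambda)u=0$, $u$ is real analytic, and
every term on the right of \eqref{3.4} vanishes almost everywhere.

If $\pi(p)\in\Pi$, then $J(p)$ consists of three balls and
$\tau_1\tau_2+\tau_1\tau_3+\tau_2\tau_3=1$. For each triple of balls, this equation defines a
set of measure zero. The first part of Lemma~\ref{lem:strict} therefore shows that $J(p)$
has length four for almost every $p$. The set where it has length four is open, so there is
a nonempty open set on which $J(p)$ is a fixed list of four balls, up to order, and
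$\pi(p)\in F\setminus F_3$. By the second part of Lemma~\ref{lem:strict} and \eqref{3.4},
these four balls are mutually tangent.

After a M\"obius transformation, we may assume that they are $B_1,\ldots,B_4$. Then
$u=W(t')=w$ on an open set, and by analyticity $u=w$ everywhere. The function $u$ tends to
zero at each point of $S^3\setminus\Lambda(\Pk)$. It does not do so at any point of
$\Lambda(\Pk)$, because it is positive and constant on orbits of $\Gamma'$. The same
description holds for $w$ and $\Lambda(\Sd)$. Hence $\Lambda(\Pk)=\Lambda(\Sd)$, and
$\Pk=\Sd$. The converse is immediate from the definition of $\delta$.
\end{proof}

\end{document}
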